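\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\jj}{\mathbf j}\newcommand{\bx}{\mathbf x}\newcommand{\fs}{\mathfrak s}
\newcommand{\hG}{\hat G}\newcommand{\hD}{\hat\Delta}\newcommand{\hu}{\hat u}
\newcommand{\sD}{\mathsf D}\newcommand{\sF}{\mathsf F}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\hs}[1]{\|#1\|_{\rm HS}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}\newtheorem{rem}[thm]{Remark}
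\numberwithin{equation}{section}
\title[Local statistics for random potentials]{Local eigenvalue statistics of nonselfadjoint Schr\"odinger operators with a random potential in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study nonselfadjoint operators in which only the potential is random, at the scale of the spacing between eigenvalues. For the operator $-h^2\Delta+ix_1$ in dimension $d\ge3$, perturbed by a complex Gaussian potential of polynomially small size, we prove that the rescaled eigenvalues converge to the bulk point process of complex symmetric Gaussian matrices. We obtain the same limit for the Anderson model with weak complex disorder on tori of dimension $d\ge2$, whose side may be any power of the mean free path larger than one. Both results hold at a fixed energy. They follow from a general criterion, whose main hypothesis is that a deterministic network has small effective resistances.
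\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A tiny perturbation can move the eigenvalues of a nonselfadjoint operator a long way. For semiclassical operators in dimension $d$, Hager and Sj\"ostrand \cite{HS} showed that a random perturbation of size $h^M$ spreads them over the range of the symbol, with the density of order $h^{-d}$ given by Weyl's law. Sj\"ostrand \cite{Sj} proved this for random potentials, when the symbol is even in $\xi$. These theorems count eigenvalues in large regions. They do not describe neighbouring eigenvalues, which lie at distance $h^{d/2}$.

Nonnenmacher and Vogel \cite{NV} answered the local question for $d=1$. There the energy shell is finite, and the problem reduces to a random matrix of bounded size. For a random potential, the rescaled eigenvalues converge to the zeros of a product of Gaussian analytic functions. In higher dimensions the reduced matrix has size $h^{1-d}$. It is local in space, and for $d\ge3$ it has far more entries than there are random variables. The difficulty becomes that of the delocalized phase of the Anderson model.

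Physicists expect that an operator which equals its transpose and has extended states behaves locally like a complex symmetric Gaussian matrix, the class AI$^\dagger$ of \cite{HKKU}. See \cite{LOS} for numerical work on complex potentials. Bulk universality is known for nonhermitian matrices with independent entries \cite{MO} and for Gaussian block band matrices \cite{Han}. For the \emph{selfadjoint} Anderson model, absolutely continuous spectrum was recently obtained in \cite{OAI}, and Yang and Yin \cite{YY} proved GOE statistics on tori of dimension $d\ge3$ at polynomially small disorder. We know of no earlier proof of random matrix statistics for a nonselfadjoint operator whose only random part is a scalar potential.

\subsection{Two model cases}
The first model is the Bloch--Torrey operator
\[
P_h=-h^2\Delta+ix_1\quad\text{on }L^2\big(\R\times(\R/2\pi\Z)^{d-1}\big).
\]
Its spectrum is empty, and its pseudospectrum fills the right half-plane. Fix $z_0$ with $E=\Re z_0>0$, a constant $C_1\ge4\sqrt E$, and $\chi\in C_c^\infty((-\pi,\pi))$ equal to $1$ near $0$. With independent standard complex Gaussians $v_m$, let
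\[
V_\omega(x)=\chi(x_1-\Im z_0)\sum_{m\in\Z^d,\ |m|\le C_1/h}v_me^{im\cdot x}.
\]
The Weyl density at $z_0$ is $\varrho_h/\pi$, where $\varrho_h=\frac14|\mathbb S^{d-1}|E^{(d-2)/2}h^{-d}$.

The second model is $H_0+\lambda V$ on $(\Z/L\Z)^d$. Here $H_0$ is the adjacency matrix and $V$ is diagonal with independent standard complex Gaussian entries. We write $\epsilon(\xi)=2\sum_j\cos\xi_j$ for the symbol of $H_0$, and $D(E)$ for its density of states on $\Z^d$.

\subsection{The limiting analytic function}
Let $\sigma_1<\sigma_2<\cdots$ be the singular values of an $(n+1)\times n$ standard real Gaussian matrix. By \cite{RR}, the variables $\frac2\pi\sqrt n\,\sigma_j$ converge jointly in law to a sequence $(\fs_j)$. Let $(g_{ij})$ be an independent infinite symmetric matrix, whose entries for $i\le j$ are independent centred circular Gaussians with $\E|g_{ij}|^2=1+\delta_{ij}$. We set
\begin{equation}\label{eq:limit}
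\cG(w)=\lim_{J\to\infty}\det\Big(\delta_{ij}+\frac{2w}{\pi}\frac{g_{ij}}{\fs_i}\Big)_{i,j\le J},\qquad \cZ=\sum_{\cG(w)=0}\delta_w .
\end{equation}
Section~\ref{s:raf} shows that $\cG$ is a random entire function. It also shows that $\cZ$ is the limit, near the origin, of the eigenvalues of a large complex symmetric matrix with entries $g_{ij}$. A function of this type appears for Ginibre matrices in \cite{Vi}. Point processes are counted with multiplicity, and their convergence is in distribution for the vague topology.

\begin{thm}\label{t:BT}
Let $d\ge3$. There is $\kappa=\kappa(d)$ such that, for any fixed $M\ge\kappa$ and $h^M\le\delta\le h^\kappa$,
\[
\sum_{z\in\operatorname{Spec}(P_h+\delta V_\omega)}\delta_{\sqrt{\varrho_h}\,(z-z_0)}\ \xrightarrow{\ d\ }\ \cZ\qquad(h\to0).
\]
\end{thm}

\begin{thm}\label{t:And}
Let $d\ge2$, $a>0$ and $|t|<1$. Let $E\in(-2d,2d)\setminus\{0\}$ be a regular value of $\epsilon$, and put $z_0=E+i\pi\lambda^2D(E)t$. If $\lambda^{-2-a}\le L\le\lambda^{-1/a}$, then
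\[
\sum_{z\in\operatorname{Spec}(H_0+\lambda V)}\delta_{\sqrt{L^d/2}\,(z-z_0)/\lambda}\ \xrightarrow{\ d\ }\ \cZ\qquad(\lambda\to0).
\]
\end{thm}

The Gaussian law of the potential is used throughout. We do not treat disorder of fixed strength, or the operator $P_h$ for $d=2$, where our resistance bound is only $O(1)$.

\section{Main results -- general framework}

We write $X\lesssim Y$ for $X\le CY$, and $X\prec Y$ if $X\le N^\eps Y$ for every $\eps>0$ and large $N$. For random quantities the latter is meant \emph{with overwhelming probability}, that is, with probability $1-O(N^{-C})$ for every $C$. The constant $c>0$ may change from line to line.

\subsection{Hermitization}
Let $\jj$ be the quaternion unit, with $\jj z=\bar z\jj$ and $\jj^2=-1$. If $Y$ is a complex symmetric $N\times N$ matrix, then $Y\jj$ is antihermitian. Put
\[
G=G[Y]=(1+Y\jj)^{-1}=R-S\jj,\qquad R=(1+Y\bar Y)^{-1},\quad S=RY.
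\]
Then $G^*G=GG^*=R$ and $G^*=iGi^{-1}$. In particular $|G_{ab}|=|G_{ba}|$ and $\sum_b|G_{ab}|^2=R_{aa}$. The orthogonal projection onto the graph of $Y$ is $\left(\begin{smallmatrix}\bar R&\bar S\\S&1-R\end{smallmatrix}\right)$, so $G$ is a coordinate for this graph. The derivative of $G$ in a symmetric direction $b$ is $\Delta=-Gb\jj G$. It satisfies $|\Delta_{ae}|=|\Delta_{ea}|$, and has the singular values of $R^{1/2}b\bar R^{1/2}$.

Given weights $\mu_a>0$, write $\hat X_{ab}=X_{ab}/\sqrt{\mu_a\mu_b}$. Kernels act on $\ell^2(\mu)$ by $(Kf)_a=\sum_bK_{ab}f_b\mu_b$, and products of kernels are operator products. Define
\[
W_{ab}=|\hG_{ab}|^2,\qquad \sD_{ab}+\sF_{ab}\jj=\hG_{ab}\hG_{ba},\qquad \theta_a=\hat R_{aa}-1.
\]
With $W'_{ab}=|\hat R_{ab}|^2$ and $W''_{ab}=|\hat S_{ab}|^2$, we have
\[
W=W'+W'',\qquad\sD=W'-W'',\qquad\sF_{ab}=-2\hat R_{ab}\hat S_{ab},\qquad W1=1+\theta .
\]
For real $f$, the network with conductances $|G_{ab}|^2$ has the energy
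\[
\cE(f)=\tfrac12\sum_{a,b}|G_{ab}|^2(f_a-f_b)^2=\tfrac12\hs{[f,G]}^2 .
\]

\subsection{A criterion for universality}
Let $A(w)$ be a deterministic symmetric $N\times N$ matrix, holomorphic on any given disc for large $N$. Let $V=\diag(\beta_a/\sqrt{\mu_a})$, with independent standard complex Gaussians $\beta_a$. We assume the following for $G=G[A(w)]$ and some $c_0>0$, locally uniformly in $w$.
\begin{enumerate}
\item[(H1)] $\mu_a\ge N^{-C}$, \ $n_0:=\sum_a\mu_a\ge N^{3c_0}$, \ $|\theta_a|\le N^{-c_0}$, \ and $(R^2)_{aa}\ge c_0\mu_a$.
\item[(H2)] $W_{ab}\prec1$ and $\sum_bW_{ab}^2\mu_b\le N^{-c_0}$.
\item[(H3)] Every real $f$ splits as $\mathrm{const}+f_1+f_2$, with $\|f_1\|_\mu^2\le K_0\cE(f)$ and $\|f_2\|_\infty^2\le N^{-c_0}\cE(f)$, where $1\le K_0\prec1$.
\item[(H4)] For $\Delta=\partial_{\Re w}G$ and $\Delta=\partial_{\Im w}G$, the quantities
\[
|\hD_{ab}|^2,\qquad \sum_b|\hD_{ab}|^2\mu_b,\qquad\|\Delta\|,\qquad\sum_{a,b}W_{ab}|\Delta_{ab}|^2
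\]
are at most $N^{-c_0}$. With $\varphi_a=-\partial_wR_{aa}/\mu_a$,
\[
Q:=\hs\Delta^2+2\langle\varphi,(1+\sD)^{-1}\varphi\rangle_\mu\longrightarrow1 .
\]
\end{enumerate}
Since $W'\ge0$ and the row sums of $W''$ are at most $1-c_0/2$, we have $1+\sD\ge c_0/2$. Hypothesis (H2) expresses dispersion, and (H3) says that large-scale resistances are small. The condition on $Q$ fixes the unit of length.

\begin{thm}\label{t:main}
Assume \textup{(H1)--(H4)}. Let $\mathsf E(w)$ be any random holomorphic symmetric matrix with $\|\mathsf E\|\le N^{-3}$ on each fixed disc, with probability tending to one. Then the zeros of $\det(A(w)+V+\mathsf E(w))$ converge to $\cZ$.
\end{thm}

\subsection{Outline of the proofs}
Sections~\ref{s:quasi} and \ref{s:inter} deduce Theorems~\ref{t:BT} and \ref{t:And} from Theorem~\ref{t:main}. The reduction by quasimodes follows the plan of \cite{HS,NV}. Section~\ref{s:raf} proves two limit theorems for random analytic functions.

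In Section~\ref{s:flow} the potential is switched on as a Brownian motion while the regularization is lowered, as in \cite{vSW,YY}. We follow three quantities: the entrywise square of the resolvent, the fourth moments of its rows, and the inverse of the form $\cE$. This choice comes from \cite{OAI}, building on \cite{BDH}, and is explained in \cite{YY}. We adapt it to the Hermitized problem with arbitrary weights.

A local law for singular values does not locate eigenvalues, and the last two sections address this. Section~\ref{s:par} finds an approximate conservation law for derivatives of $G$. It controls the dependence on $w$, and it allows us in Section~\ref{s:loc} to replace the last part of the diagonal noise by a full Gaussian matrix. The determinant then reduces to a block with an explicit conditional law.

\section{Quasimodes and Grushin problem}\label{s:quasi}

By translation we may take $\Im z_0=0$. Write points as $\bx=(x,y)$ with $x=x_1$, and let $|z-z_0|\lesssim h^{d/2}$. On the channel $e^{ik\cdot y}$, the operator $P_h-z$ acts as $-h^2\partial_x^2+ix-\zeta$, with $\zeta=z-|hk|^2$. Put $\Phi(\xi)=\xi^3/3-\zeta\xi$. After a semiclassical Fourier transform this operator is $\Phi'-h\partial_\xi$, and its inverse has the kernel
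\begin{equation}\label{eq:ker}
h^{-1}e^{(\Phi(\xi)-\Phi(\xi'))/h}\,1_{\xi<\xi'} .
\end{equation}
For $|hk|^2<E$ let $a=a_k=(E-|hk|^2)^{1/2}$. Fix large constants $B_1\ll B_2$ depending on $d$, and put $\ell^2=B_1\sqrt E\,h\log(1/h)$. A channel is \emph{retained} if $a^3\ge B_2h\log(1/h)$, and \emph{good} if $a\ge h^{1/100}$. Set
\[
u_k(x)=\frac{(a/\pi h)^{1/2}}{(2\pi ah)^{1/4}}\int_{\xi<a}e^{(ix\xi+\Phi(\xi)-\frac23\zeta^{3/2})/h}d\xi,\qquad
\varkappa_k=\Big(\frac{2ah}\pi\Big)^{1/2}e^{-4\zeta^{3/2}/3h},
\]
and $\phi_k=u_k(x)e^{ik\cdot y}$.

\begin{lem}\label{l:quasi}
For retained $k$ and all $x$,
\[
|u_k|+\sqrt{ah}\,|\partial_zu_k|\lesssim(ah)^{-1/4}\big(e^{-x^2/9ah}+h^{B_2/3}\big).
\]
The ratio of $u_k$ to $(2\pi ah)^{-1/4}e^{-iax/h-x^2/4ah}$ is $1+o(1)$ for $|x|\le\sqrt{ah}$. For good $k$ and $|x|\le\ell$ it is $1+O(h^{1/3})$, and
\[
\partial_z\log u_k=-\frac{ix}{2ah}+O\big(a^{-3}(1+x^2/h)\big).
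\]
This also holds when $a$ is a continuous parameter.
\end{lem}

\begin{proof}
We have $\zeta=a^2+O(h^{3/2})$, and the error is harmless. With $\xi=-a+t$ the phase is $-iax+ixt-at^2+t^3/3$. Move the contour to $t+i\eta$, with $|\eta|\le a/2$. For $t\le2a$ the real part of the phase is at most $-x\eta+2a\eta^2-at^2/3$. Take $\eta=x/4a$ if $|x|\le2a^2$, and $\eta=\frac a2\operatorname{sgn}x$ otherwise. On the end segment the real part is at most $-a^3$. This gives the bound, since $\partial_z$ inserts the factor $-(\xi+\sqrt\zeta)/h$. The asymptotics are the saddle point expansion at $t\approx ix/2a$, whose large parameter is $a^3/h$. The cubic term contributes $O(|x|^3/a^3h)$.
\end{proof}

The bilinear rank one operator $\varkappa_k^{-1}u_k\otimes u_k$ has the kernel \eqref{eq:ker}, with $1_{\xi<\xi'}$ replaced by $1_{\xi<a}1_{\xi'>-a}$. Where these indicators differ, $\xi$ and $\xi'$ lie in one interval of monotonicity of $\xi^3/3-a^2\xi$, and the exponent is at most $-c|\xi-\xi'|^3/h+O(1)$. By Schur's test the difference has norm $O(h^{-2/3})$. The same bound holds for \eqref{eq:ker} when $|hk|^2\ge E$. Hence
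\[
(P_h-z)^{-1}=(2\pi)^{1-d}\sum_{k\text{ retained}}\varkappa_k^{-1}\phi_k\otimes\phi_{-k}+R_0(z),\qquad\|R_0\|\lesssim h^{-2B_2},
\]
with $R_0$ holomorphic and symmetric. Let $L=2\lfloor C_1/h\rfloor+1$. Our \emph{sites} are the points of the grid $(2\pi/L)\Z^d$ modulo $2\pi$ with $|x|\le\ell$, and $N$ is their number.

\begin{prop}\label{p:grushin}
Fix $C$, and take $B_1,B_2,\kappa$ large enough. With probability tending to one, the eigenvalues of $P_h+\delta V_\omega$ with $|z-z_0|\lesssim h^{d/2}$ are the zeros of
\[
\det\Big(c_{h,\delta}\varkappa_k\delta_{k,-l}+\sum_{\bx}\beta_\bx\phi_k(\bx)\phi_l(\bx)+O(h^C)\Big)_{k,l\ \mathrm{retained}} .
\]
Here the $\beta_\bx$ are independent standard complex Gaussians, $|\log c_{h,\delta}|\lesssim\log(1/h)$, and the error is holomorphic and symmetric.
\end{prop}

\begin{proof}
We may assume that $|v_m|\le1/h$ for all $m$. Then $1+\delta V_\omega R_0$ is invertible. Factor it out of $1+\delta V_\omega(P_h-z)^{-1}$. The eigenvalues are then the zeros, with multiplicity, of the determinant of
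\[
(2\pi)^{d-1}\delta^{-1}\varkappa_k\delta_{k,-l}+\int\phi_k(1+\delta V_\omega R_0)^{-1}V_\omega\phi_l .
\]
Dropping $\delta V_\omega R_0$ costs an arbitrarily high power of $h$ when $\kappa$ is large. The Fourier coefficients of $\chi\phi_k\phi_l$ are $O(h^\infty)$ for $|m|>3\sqrt E/h$. Complete $(v_m)$ to a Gaussian array on the cube $|m|_\infty\le C_1/h$, and let $\beta$ be its normalized discrete Fourier transform. Parseval's formula turns $\int V_\omega\phi_k\phi_l$ into a constant times the grid sum of $\beta\chi\phi_k\phi_l$, up to $O(h^\infty)$. By Lemma~\ref{l:quasi} the points with $|x|>\ell$ may be dropped.
\end{proof}

\section{Interaction between the quasimodes}\label{s:inter}

We now verify (H1)--(H4), first for $P_h$ with $z=z_0+\varrho_h^{-1/2}w$, and then for the lattice model.

\subsection{The weights}
Let $J\asymp h^{1-d}$ be the number of good channels, and $g_a(x)=(2\pi ah)^{-1/2}e^{-x^2/2ah}$. Sinkhorn's diagonal scaling of a symmetric matrix with positive entries gives a decreasing function $\varpi>0$ with
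\[
\varpi(a)=J^{-1}\sum_{l\text{ good}}(a+a_l)^{-1/2}\varpi(a_l)^{-1}.
\]
We have $\varpi\asymp1$. Indeed, if $\Lambda$ is the mean of $1/\varpi(a_l)$, then $\varpi\gtrsim\Lambda$. Since $\sum a_l^{-1}\lesssim J$, the Cauchy--Schwarz inequality gives $\varpi^2\lesssim\Lambda/\min\varpi\lesssim1$, and so $\Lambda\gtrsim1$. Put
\[
p(x)=C_h\sum_{l\text{ good}}g_{a_l}(x)/\varpi(a_l),\qquad\mu_\bx=p(x)^2 .
\]
Let $\hu_k$ be the unit vector proportional to $(\sqrt{p(x)}\,\phi_k(\bx))_\bx$. These vectors are orthonormal. Since $\int pg_a$ is proportional to $\varpi(a)$, we can choose $C_h$ so that, for good $k$,
\begin{equation}\label{eq:prof}
|\hu_k(\bx)|^2=C_h\frac{p(x)g_{a_k}(x)}{\varpi(a_k)}(1+O(h^c)).
\end{equation}
The sum of \eqref{eq:prof} over good $k$ is $\mu_\bx(1+O(h^c))$. There are $O(Ja^2)$ retained channels with $a_k\le a$, and $g_{\sqrt E}\prec J^{-1}\sum_{\rm good}g_{a_l}$ on $|x|\le\ell$. Lemma~\ref{l:quasi} therefore gives, for any small fixed $c_3>0$,
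\begin{equation}\label{eq:dom}
\sum_{k\text{ not good}}|\hu_k|^2\lesssim h^c\mu,\qquad
\mu\lesssim\sum_{a_k\ge c_3}|\hu_k|^2,\qquad
\sum_k\Big(|\nabla_z\hu_k|^2+\frac{|\hu_k|^2}{a_kh}\Big)\prec\frac\mu h .
\end{equation}

Let $U(z)$ have the columns $\sqrt p\,\phi_k$, multiplied by a common constant so that their norms are $\asymp1$. Up to a constant factor, the matrix of Proposition~\ref{p:grushin} is $\varkappa(z)+U^TVU+O(h^C)$, where $\varkappa(z)$ is its deterministic part. Complete $U(z)$ to an invertible matrix $\tilde U(z)$ by an orthonormal basis of $(\operatorname{ran}U(z_0))^\perp$, and set
\[
A=\tilde U^{-T}(\varkappa\oplus t\,\mathrm{Id})\tilde U^{-1}.
\]
For very large $t$, Schur's formula identifies the eigenvalues with the zeros of $\det(A+V+\mathsf E)$, with $\|\mathsf E\|\le N^{-3}$. As $t\to\infty$, $G[A]$ converges with its derivatives to $R-S\jj$, where
\begin{equation}\label{eq:GBT}
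R=\sum_k\frac{\bar{\hu}_k\hu_k^T}{1+|\hat\varkappa_k|^2},\qquad
S=\sum_k\frac{\hat\varkappa_k\,\bar{\hu}_k\hu_{-k}^*}{1+|\hat\varkappa_k|^2}.
\end{equation}
Here $\hat\varkappa_k$ is $\varkappa_{k,-k}(z)$ divided by the squared norm of column $k$. It is $O(h^\infty)$ unless $a_k^3\prec h$, and $|\nabla_z\hat\varkappa_k|\lesssim|\hat\varkappa_k|a_k/h$. We may take $t$ as large as we like, so it suffices to check the hypotheses for \eqref{eq:GBT}.

\subsection{Self-consistency and dispersion}
Hypothesis (H1), with $n_0\sim J$, and the bound $W\lesssim1$ follow from \eqref{eq:prof} and \eqref{eq:dom}. For the rest of (H2), fix $\bx$. By Parseval's formula in $y'$, the slab $|x-x'|\le h^{3/4}$ carries $O(h^c)$ of the mass $W_{\bx\bx'}\mu_{\bx'}$. Outside the slab, $\hG_{\bx\bx'}$ is, up to $O(h^c)$, a normalized sum over good $k$ of
\[
\varpi(a_k)^{-1}\big(g_{a_k}(x)g_{a_k}(x')\big)^{1/2}\exp i\big(a_k(x-x')/h+k\cdot(y'-y)\big).
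\]
Along a line in the direction $k_1$, the normalized amplitude has supremum and variation $\prec h^{-1/200}J^{-1}$. The second derivative of the phase has modulus between $ch|x-x'|$ and $Ch^{0.97}|x-x'|$. Van der Corput's second derivative test gains a factor $h^{1/8}$ on each line. Hence $W_{\bx\bx'}\lesssim h^c$ outside the slab, and (H2) follows.

\subsection{Resistance}
Write $f=\sum_qf_q(x)e^{iq\cdot y}$. Let $\Pi$ project onto the range of $R$. From $\cE(f)\ge\frac12\hs{(1-\Pi)fR}^2$ we get $\cE(f)\gtrsim\sum_q\cE_q(f_q)$, where
\[
\cE_q(g)=\sum_{a_k\ge c_3}e_k,\qquad e_k=\min_{C_k}\|ge^{iq\cdot y}\hu_k-C_k\hu_{k+q}\|^2,
\]
and $\hu_{k+q}=0$ if $k+q$ is not retained. Let $\|g\|_I^2$ be the mean of $|g|^2$ on $I=\{|x|\le\sqrt h\}$. For $a_k\ge c_3$, the measure $|\hu_k|^2$ is comparable on $I$ to the uniform probability. Every retained $\hu_l$ has mass $\gtrsim1$ there. So $|C_k|\lesssim\|g\|_I+\sqrt{e_k}$, and \eqref{eq:dom} gives
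\begin{equation}\label{eq:tail}
\|g\|_\mu^2\lesssim\cE_q(g)+J\|g\|_I^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:core}
J\min(1,h|q|^2)\|g\|_I^2\lesssim\cE_q(g).
\end{equation}
Let $c_4$ be small, and then $c_3\ll c_4$. If $h|q|\ge c_4$, then $k+q$ is not retained for a positive proportion of the $k$, which proves the claim. Otherwise take $a_k\ge\sqrt E/2$. By Lemma~\ref{l:quasi}, on $I$ the function $g$ is within $O(\sqrt{e_k})$ of a multiple of
\[
\psi_k=\exp\big(-i\alpha_kx/h+O(h|q|)\big),\qquad\alpha_k=a_{k+q}-a_k .
\]
For a positive proportion of pairs we have $|\alpha_k-\alpha_{k'}|\asymp h|q|$. The angle between $\psi_k$ and $\psi_{k'}$ is then $\gtrsim\min(1,\sqrt h|q|)$. Averaging over these pairs proves \eqref{eq:core}.

For $|q|\ge h^{-1/2}$ we conclude that $\|f_q\|_\mu^2\lesssim\cE_q(f_q)$. For $|q|<h^{-1/2}$, let $c_q$ be the mean of $f_q$ on $I$. Since $\psi_k=1+O(\sqrt h|q|)$, \eqref{eq:core} gives
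\[
J\|f_q-c_q\|_I^2+Jh|q|^2|c_q|^2\lesssim\cE_q(f_q).
\]
Lemma~\ref{l:quasi} also gives $\cE_q(1)\lesssim Jh|q|^2$. Applying \eqref{eq:tail} to $f_q-c_q$ yields $\|f_q-c_q\|_\mu^2\lesssim\cE_q(f_q)$. Thus (H3) holds with $f_2=\sum_{0<|q|<h^{-1/2}}c_qe^{iq\cdot y}$, because
\[
\|f_2\|_\infty^2\lesssim\frac{\cE(f)}{Jh}\sum_{0<|q|<h^{-1/2}}|q|^{-2}\prec h^{(d-1)/2}\cE(f)\qquad(d\ge3).
\]

\subsection{The local density}
Differentiate \eqref{eq:GBT} in $w$. The terms where a scalar coefficient is differentiated involve $\prec Jh^{2/3}$ channels, each with coefficient $\prec h^{d/2-2/3}$. Their squared Hilbert--Schmidt norm is $\prec h^{1/3}$, and they satisfy the four bounds of (H4). For the other terms, \eqref{eq:dom} shows that $|\hD_{\bx\bx'}|^2$ and its row integrals are $\prec J^{-1}$, while $\|\Delta\|^2\lesssim h^{d-4/3}$ and $\hs\Delta\lesssim1$. The fourth bound then follows from
\begin{equation}\label{eq:CS}
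\sum W_{ab}|\Delta_{ab}|^2\le\Big(\sum W_{ab}^2\mu_a\mu_b\Big)^{1/2}\max|\hD_{ab}|\,\hs\Delta .
\end{equation}

Channels that are not good contribute $o(1)$ to $\hs\Delta$ and to $\|\varphi\|_\mu$. Let $\langle\cdot\rangle_k$ be the average against $|\hu_k|^2$, and put $\ell_k=g_{a_k}'/g_{a_k}$ and $\ell_*=p'/p$. By Lemma~\ref{l:quasi}, $\partial_z\log u_k\approx i\ell_k/2$. Therefore
\[
\hs\Delta^2=\frac1{2\varrho_h}\sum_k\langle\ell_k^2\rangle_k+o(1),\qquad
\Big\|\varphi+\frac{i\ell_*}{2\sqrt{\varrho_h}}\Big\|_\mu=o(1).
\]
As $\ell_*$ is odd in $x$ and $\|W''\|=o(1)$, we have $\|\sD\varphi\|_\mu=o(1)$. The definition of $p$ gives $\sum_k\langle\ell_*^2\rangle_k\sim\sum_k\langle\ell_*\ell_k\rangle_k$. Integration by parts against $pg_{a_k}$ gives $\langle\ell_k(\ell_k+\ell_*)\rangle_k\sim1/(a_kh)$. Hence
\[
Q=\varrho_h^{-1}\sum_{k\text{ good}}\frac1{2a_kh}+o(1)\longrightarrow1 .
\]
Theorem~\ref{t:BT} now follows from Theorem~\ref{t:main}.

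\subsection{The lattice model}
Let $N=L^d$, $\Gamma=\pi\lambda^2D(E)$, $p=\Gamma\sqrt{1-t^2}$ and $\mu_a=\mu=p^2/\lambda^2$. Take $A=(H_0-z)/p$ with $z=z_0+\lambda\sqrt{2/N}\,w$. We compute at $w=0$; bounded $w$ only changes the parameters by a relative amount $N^{-c}$. The matrix $R$ is the Fourier multiplier
\[
r=\frac{p^2}{(\epsilon-E)^2+\Gamma^2},\qquad\text{and}\qquad S=r\,\frac{\epsilon-z_0}p .
\]
These functions are analytic in a strip of width $c\lambda^2\gg1/L$, so sums over momenta equal integrals up to $O(\lambda^\infty)$. As $D$ is smooth near $E$, we find $R_{aa}/\mu=1+O(\lambda^c)$ and $(R^2)_{aa}/\mu\to(1-t^2)/2$. This is (H1).

The level sets of $\epsilon$ near $E$ are analytic hypersurfaces with no flat component. The Fourier transforms of smooth densities on them are therefore $O(\langle x\rangle^{-c})$ \cite[Ch.~VIII, \S3]{St}. Integrating over the level gives $|\hG_{0x}|\prec\langle x\rangle^{-c}$. Splitting $\sum_xW_{0x}^2\mu$ at $|x|=\lambda^{-1/d}$ proves (H2).

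The form $\cE$ is a Fourier multiplier, bounded below by the mean over $\xi$ of $\frac12|r(\xi+q)-r(\xi)|^2$. No translation $q\ne0$ preserves $\{\epsilon=E\}$. Indeed, reflecting each $\xi_j$ forces $q\in\{0,\pi\}^d$, and then $E=0$. Moreover, the normals to this surface span $\R^d$. By compactness, for each $q$ there is a patch of fixed size on which $|\epsilon(\xi+q)-\epsilon(\xi)|\gtrsim|q|$. Integrating across the shell of width $\Gamma$ shows that the multiplier is $\gtrsim\mu\min(1,|q|^2/\lambda^4)$. Let $f_2$ be the part of $f$ with $0<|q|<\lambda^2$. Then $\|f_2\|_\infty^2\prec\lambda^{2(d-1)}\cE(f)$, and (H3) holds.

Finally $b=\partial_wA$ is a scalar with $b^2=2/n_0$. The four bounds of (H4) follow from $\Delta=-Gb\jj G$ and \eqref{eq:CS}. The same Lorentzian integrals give
\[
\hs\Delta^2\to1-t^2,\qquad\sD1\to-t^2,\qquad n_0|\varphi|^2\to\tfrac12t^2(1-t^2),
\]
with $\varphi$ constant. So $Q\to1$, and Theorem~\ref{t:And} follows from Theorem~\ref{t:main}.

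\section{Random analytic functions}\label{s:raf}

The squares $x_j$ of the singular values of an $(n+1)\times n$ real Gaussian matrix have density proportional to $\prod_{i<j}|x_i-x_j|e^{-\sum x_j/2}$. By \cite{Sz}, the $j$-th smallest singular value exceeds $cj/\sqrt n$ with probability at least $1-Ce^{-cj^2}$, for $j\le n/2$. (The bound is stated there for square matrices, and adding a row can only help.) Hence $\max_jj/(\sqrt n\,\sigma_j)$ is tight, and $\inf_j\fs_j/j>0$ almost surely. We call a random sequence $\sigma_1<\dots<\sigma_k$ \emph{of hard edge type} if, as $k\to\infty$, the $k\sigma_j$ converge jointly to $(\fs_j)$ and $\max_jj/(k\sigma_j)$ is tight.

\begin{lem}\label{l:edge}
Let $\sigma_{k+1}<\sigma_{k+2}<\cdots$ be given. Suppose that for each fixed $C\ge2$,
\begin{equation}\label{eq:outer}
\max_{k<l\le Ck}|k\sigma_l/l-1|\to0,\qquad\limsup_{k\to\infty}\frac Ck\sum_{l>Ck}\sigma_l^{-2}\le C_2,
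\end{equation}
with $C_2$ independent of $C$. Write $x_j=\sigma_j^2$, and give $0<x_1<\dots<x_k<x_{k+1}$ the density proportional to $\prod_{i\le k}\prod_{l>i}(x_l-x_i)$. Then $(\sigma_j)_{j\le k}$ is of hard edge type.
\end{lem}

\begin{proof}
Fix $\eps>0$, and integers $C'\gg C\gg1/\eps$. Let $\sigma'_j$ be the Gaussian singular values for $n=C'k$, multiplied by $2\sqrt n/\pi k$. By the quarter circle law, with probability tending to one, $|k\sigma'_l/l-1|\le\eps/4$ for $k<l\le Ck$ and $\sum_{l>Ck}(\sigma_l')^{-2}\lesssim k/C$.

Condition on $(\sigma'_l)_{l>k}$. Both laws have the form $\prod_{i<j\le k}(x_j-x_i)\prod_ie^{-U(x_i)}$. Ours has $\partial_xU=\sum_{l>k}(x_l-x)^{-1}$, and the Gaussian one has an additional constant $O(k/C')$. Let $U_\pm$ be the potentials for $(1\pm\eps)\sigma'$. The indices $l\le2k$ contribute at least $c\eps k$ to $\partial_x(U-U_+)$ and to $\partial_x(U_--U)$. The other indices $l\le Ck$ contribute nonnegative terms, and the rest is $O(k/C)$. So both differences are increasing, with the value $+\infty$ beyond the smaller domain.

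The Vandermonde factor on ordered configurations is log-supermodular. The Holley--Preston inequality \cite{Pr} states that $f_1(x\vee y)f_2(x\wedge y)\ge f_1(x)f_2(y)$ implies that the density $f_1$ stochastically dominates $f_2$. It places $(\sigma_j)_{j\le k}$ between $(1-\eps)\sigma'$ and $(1+\eps)\sigma'$. Let $k\to\infty$, and then $\eps\to0$.
\end{proof}

\begin{prop}\label{p:det}
Let $\Sigma=\diag(\sigma_j)$ be of hard edge type, and let $U$ be an independent Haar unitary. Let $K(w)$ be deterministic, symmetric and holomorphic, with $\hs{K(w)-wK_1}\to0$ locally uniformly, $\|K_1\|\to0$ and $\hs{K_1}\to2/\pi$. Let $K_2(w)$ be any random holomorphic symmetric matrix with $\hs{K_2}\le k^{-2}$. Then
\[
\det\big(1+\Sigma^{-1}U^*(K(w)+K_2(w))\bar U\big)\ \xrightarrow{\ d\ }\ \cG(w)
\]
locally uniformly, and the zeros converge to $\cZ$.
\end{prop}

\begin{proof}
Write $K^U=U^*K\bar U$. The principal minors of $K^U$ are orthogonal in $L^2$, since the columns of $U$ may be multiplied by phases. We claim that for $|I|=r$,
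\begin{equation}\label{eq:minor}
\E|\det K^U_I|^2\le(r+1)!\,(e\hs K/k)^{2r}.
\end{equation}
We may take $K=\diag(\kappa_t)$. Let $X$ be a $k\times r$ complex Gaussian matrix. Then $\det X^TKX$ has the law of $\det K^U_I$ times an independent copy of $\det X^*X$, whose mean is $k!/(k-r)!\ge(k/e)^r$. By the Cauchy--Binet formula,
\[
\E|\det X^TKX|^2=r!\,(r+1)!\sum_{t_1<\dots<t_r}\prod_i|\kappa_{t_i}|^2\le(r+1)!\,\hs K^{2r}.
\]
This proves \eqref{eq:minor}.

Condition on $\Sigma$ with $k\sigma_j\ge cj$, and expand the determinant for $K_2=0$ in principal minors. Since $\sum_{|I|=r}\prod_{j\in I}j^{-2}=\pi^{2r}/(2r+1)!$, the expansion is bounded in $L^2$. The terms with $I\not\subset[1,J]$ tend to $0$ as $J\to\infty$, uniformly in $k$. The same argument, with $\E|\det g_I|^2=(r+1)!$, shows that \eqref{eq:limit} converges. For fixed $J$, the corner of $kK_1^U$ is asymptotic to that of $\sum_t\kappa_tX_tX_t^T$, where $X_t$ are the rows of $X$ and $\kappa_t$ the singular values of $K_1$. It converges to $\frac2\pi(g_{ij})$ by the central limit theorem. By \eqref{eq:minor}, the corner of $k(K(w)-wK_1)^U$ tends to $0$. This proves the case $K_2=0$.

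Now add to $K$ a symmetric matrix whose entries range over circles of radius $1/k$. The $L^2$ bound still holds, so the determinant is bounded in probability in the Hardy space of this polydisc, also after averaging over a circle in $w$. By Cauchy--Schwarz, adding $K_2$ changes it by $O(1/k)$ in probability. Since $\cG(0)=1$, Hurwitz's theorem gives the convergence of the zeros.
\end{proof}

\begin{rem}
In Takagi's decomposition $Y=U\Sigma U^T$, Lebesgue measure on complex symmetric matrices is a constant times $\prod_{i<j}|x_i-x_j|\,dx\,dU$, with $x_j=\sigma_j^2$. So $(g_{ij})_{i,j\le k}$ has the singular values of a $(k+1)\times k$ real Gaussian matrix, and $U$ is Haar. Proposition~\ref{p:det}, with $K(w)=-\frac2\pi k^{-1/2}w$, shows that its eigenvalues converge to $\cZ$.
\end{rem}

\section{The resolvent flow}\label{s:flow}

Let $V_t$ be a diagonal complex Brownian motion with $V_1=V$. Given a \emph{final scale} $1\le\nu\le N^{c_0}$, put
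\[
n=(1-t)n_0+\nu,\qquad Y=\frac{n_0}n(A+V_t),\qquad\tau=e^{-s}=\frac n{n_0+\nu}.
\]
We use the time $s$, which ranges over an interval of length $O(\log N)$. From now on $\mu$ denotes the original weights multiplied by $n/n_0$, so that $\sum\mu_a=n$. At $s=0$, with $\eta=\nu/n_0\le N^{-2c_0}$, the matrix $G$ has become $(1+\eta)G(1+\eta G)^{-1}$. Its derivatives and commutators are multiplied on both sides by $(1+\eta G)^{-1}$, and by $1+\eta$. So the hypotheses persist up to constant factors.

We have $dY=Y\,ds+d\xi$, where $d\xi=\diag(d\beta_a/\sqrt{\mu_a})$ and the $\beta_a$ are standard complex Brownian motions. For a quaternion $q=q_1+q_2\jj$ we have $d\beta\,\jj\,q\,d\beta\,\jj=-\bar q_1\,ds$. It\^o's formula gives
\begin{equation}\label{eq:sde}
dG=-G\,ds-G\theta G\,ds-G\,d\xi\,\jj G ,
\end{equation}
or equivalently
\[
d\hG_{ab}=-(\hG\theta\hG)_{ab}\,ds-\sum_e\sqrt{\mu_e}\,\hG_{ae}\,d\beta_e\,\jj\,\hG_{eb}.
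\]
We use the matrix Freedman inequality \cite{BGM}: if a continuous $N\times N$ martingale has both its matrix quadratic variations bounded by $v$, then it exceeds $u$ in norm with probability at most $2Ne^{-cu^2/v}$.

Let $\cR$ be the inverse of $\cE$, that is, $\cR(j)=\sup_f(2\sum j_af_a-\cE(f))$ for $\sum j_a=0$. We write $\mu^{-1}$ for the form $\sum j_a^2/\mu_a$. By (H3),
\begin{equation}\label{eq:R0}
\cR_0(j)\lesssim K_0\tau\sum_aj_a^2/\mu_a+N^{-c_0}\Big(\sum_a|j_a|\Big)^2 .
\end{equation}
Put $\bar\sD=\tau\sD_0(1+(1-\tau)\sD_0)^{-1}$, which solves $\partial_s\bar\sD=-\bar\sD-\bar\sD^2$. Then $\|\bar\sD\|\lesssim\tau$ and $1+\bar\sD\ge c$. Finally let $y_a=\sum_bW_{ab}^2\mu_b$.

Fix $0<\eps\le c_0/2$, put $\gamma=N^{-\eps/4}$, and consider the times with $n\ge N^\eps$. Let $T$ be the first of these times at which one of the bounds
\begin{equation}\label{eq:boot}
|\hG_{ab}(s)-\hG_{ab}(0)|\le\gamma,\qquad\|\sD-\bar\sD\|\le\gamma^{1/4},\qquad\cR\le(1+\gamma^{1/4})(\cR_0+\mu^{-1})
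\end{equation}
is saturated, and let $T=\infty$ if there is none.

\begin{prop}\label{p:flow}
With overwhelming probability $T=\infty$. Moreover $\|\theta\|_\infty\prec\gamma^2$, $\|\sF\|\prec\tau+\gamma^{1/2}$, and $y_a\prec\gamma^4$ at each time. In particular $\tr R=n(1+O(\gamma))$.
\end{prop}

\begin{proof}
We work before $T$, where $|\theta_a|\le2\gamma$. Let $W^\flat_{ab}$ be $2W_{ab}(0)$ if $W_{ab}(0)\ge\gamma^2$, and $0$ otherwise. By (H2),
\begin{equation}\label{eq:master}
W_{ab}\le\gamma+W^\flat_{ab},\qquad W^\flat_{ab}\prec1,\qquad\sum_bW^\flat_{ab}\mu_b\le\gamma .
\end{equation}

\emph{Step 1: the kernels $\sD$ and $\sF$.} The complex part of $\hG_{eb}\hG_{be}$ is $\sD_{eb}$. Hence, as operators,
\[
d(\sD+\sF\jj)=-(\sD+\sF\jj)(1+\sD)\,ds+O(\gamma)\,ds+dM ,
\]
where the terms containing $\theta$ are bounded by Schur's test. Take a real component of $M$. Its two quadratic variation densities, evaluated on a real $f$, are bounded by sums of the form
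\[
\sum_{a,e}W_{ae}\,|(\hG fq\hG)_{ae}|^2\mu_a\mu_e,\qquad q\text{ a unit quaternion}.
\]
Insert \eqref{eq:master}. The first part is at most $\gamma\hs{GfqG}^2\lesssim\gamma\|f\|_\mu^2$. For the second, use $|(\hG fq\hG)_{ae}|^2\le(W|f|)_a(W|f|)_e$ and Schur's test, which give the same bound. So $\|M\|\prec\gamma^{1/2}$. Since $\int(\|\sD\|+\|\bar\sD\|)\,ds\lesssim1$, Gronwall's lemma gives $\|\sD-\bar\sD\|\prec\gamma^{1/2}$ and the bound on $\sF$.

\emph{Step 2: the resistance.} The It\^o term of $|G_{ab}|^2$ is $\sum_e|G_{ae}|^2|G_{eb}|^2/\mu_e$. With $R_{ee}$ in place of $\mu_e$, these conductances have the energy $2\cE-\cE\diag(R_{ee})^{-1}\cE$. Also $[f,G\theta G]=[f,G]\theta G+G\theta[f,G]$. Thus, in the sense of forms,
\[
d\cE=-\cE\mu^{-1}\cE\,ds+O(\gamma)\cE\,ds+\sum_\alpha X_\alpha\,dB_\alpha ,
\]
with two real Brownian motions $B_\alpha$ for each site $e$. Writing $C=[f,G]$, the charge $X_\alpha f$ satisfies
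\[
|(X_\alpha f)_a|\le\mu_e^{-1/2}|G_{ae}|\big(|(GC^*)_{ea}|+|(C^*G)_{ae}|\big).
\]
Cauchy--Schwarz gives $\sum_\alpha(\sum_a|(X_\alpha f)_a|)^2\lesssim\hs C^2$. Next, use \eqref{eq:master} and $|(GC^*)_{ea}|^2\le R_{ee}\sum_b|C_{ab}|^2$, and likewise for $C^*G$. This gives $\sum_{\alpha,a}(X_\alpha f)_a^2/\mu_a\lesssim\gamma\hs C^2$. By \eqref{eq:R0} and \eqref{eq:boot}, it follows that $\sum X_\alpha\cR X_\alpha\prec\gamma\cE$. Consequently
\[
d\cR=\mu^{-1}ds+O_\prec(\gamma)\cR\,ds-\sum_\alpha\cR X_\alpha\cR\,dB_\alpha .
\]
On each unit time interval, normalize the martingale by the value of $\cR_0+\mu^{-1}$ at the end of the interval. Its quadratic variation is then $\prec\gamma$. The form $\cR_0+\mu^{-1}$ increases with time, and $\int_0^s\mu^{-1}\le\mu^{-1}$. So $\cR\le(1+O_\prec(\gamma^{1/2}))(\cR_0+\mu^{-1})$.

For $f$ of mean zero, use $\cE(f)\ge2\|f\|_\mu^2-\cR(\mu f)$. Since $\langle f,Wf\rangle_\mu=\langle f,(1+\theta)f\rangle_\mu-\cE(f)$, we obtain for every real $f$
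\begin{equation}\label{eq:SP}
\langle f,Wf\rangle_\mu\le(2\gamma^{1/4}+CK_0\tau)\|f\|_\mu^2+CN^{-c_0}\Big(\sum\mu_a|f_a|\Big)^2+\frac1n\Big(\sum\mu_af_a\Big)^2 .
\end{equation}

\emph{Step 3: fourth moments.} Let $I_a=\langle W_{a\cdot},WW_{a\cdot}\rangle_\mu$. It\^o's formula and H\"older's inequality give
\[
dy_a\le(-y_a+6I_a+C\gamma y_a^{3/4})\,ds+dM,\qquad d\langle M\rangle\le16y_aI_a\,ds .
\]
By \eqref{eq:SP}, $I_a\le b_sy_a+C\gamma^4$ with $b_s=\min(3,2\gamma^{1/4}+CK_0\tau)$. Note that $\int b_s\,ds\lesssim1+\log K_0$. By Young's inequality, the drift of $y_a^p$ is at most $C_p(b_sy_a^p+\gamma^{4p})$. Hence $\E[y_a^p1_{s<T}]\prec\gamma^{4p}$ for every $p$. The martingale part of $\hG_{ab}$ has quadratic variation at most $\int\sqrt{y_ay_b}\,ds$, so it is $\prec\gamma^2$.

\emph{Step 4: the entries.} The diagonal of \eqref{eq:sde} reads
\begin{equation}\label{eq:theta}
d\theta=-\sD\theta\,ds+dM,\qquad\|M\|_\infty\prec\gamma^2 .
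\end{equation}
Interpolating between $\ell^2$ and $\ell^\infty$ gives $\|\sD\|_{\ell^p(\mu)}\lesssim(\tau+\gamma^{1/4})^{2/p}$. For each fixed $p$ this has a bounded integral in $s$. So $\|\theta\|_{\ell^p(\mu/n)}\prec\gamma^2$. As $p$ is arbitrary and $\mu_a\ge N^{-C}$, we get $\|\theta\|_\infty\prec\gamma^2$. The drift of $\hG_{ab}$ is at most $2\|\theta\|_\infty$. All the bounds \eqref{eq:boot} are therefore strictly improved, with overwhelming probability.
\end{proof}

\section{Dependence on a parameter}\label{s:par}

Perturb the flow at a time $s_0$ in a symmetric direction $b_0$, known at that time. At time $s$ the perturbation is $b=e^{s-s_0}b_0$. Let $\Delta=-Gb\jj G$, and put
\[
m=\hs\Delta^2=\tr(Rb\bar Rb^*),\qquad F=Rb\bar S,\qquad\varphi_a=F_{aa}/\mu_a .
\]
The vector $-\varphi$ is the holomorphic derivative of $\theta$. As $-F$ is the complex part of $G^*\Delta$, we have
\begin{equation}\label{eq:phi}
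|\varphi_a|^2\le2\rho_a,\qquad\rho_a:=\sum_e|\hD_{ae}|^2\mu_e,\qquad\sum_a\rho_a\mu_a=m .
\end{equation}
Define
\[
Q=m+2\langle\varphi,(1+\bar\sD)^{-1}\varphi\rangle_\mu\asymp m,\qquad\Xi=\sum_{a,e}W^\flat_{ae}|\Delta_{ae}|^2 .
\]
In $\Xi$, and in the pointwise bounds below, we include both directions $b$ and $ib$.

\begin{lem}\label{l:cons}
Before $T$, up to martingale terms,
\[
dQ=O(\gamma^{1/4}m+\Xi)\,ds,\qquad d\Xi\le(-\Xi+O_\prec(\gamma)m)\,ds .
\]
In particular $\E[m(s)1_{s<T}\mid\mathcal F_{s_0}]\prec m(s_0)$.
\end{lem}

\begin{proof}
The complex part of \eqref{eq:sde} is
\begin{equation}\label{eq:dR}
dR=-R\,ds-(R\theta R-S\theta\bar S)\,ds-(R\,d\xi\,\bar S+S\,d\bar\xi\,R).
\end{equation}
The second term lies between $\pm C\gamma R$, since $R^2+SS^*=R$. The covariation of $R$ and $\bar R$ in $m$ equals $2\sum|F_{aa}|^2/\mu_a$. So the drift of $m$ is $2\|\varphi\|_\mu^2+O(\gamma)m$.

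Equations \eqref{eq:sde} and \eqref{eq:theta} hold for all initial data, so we may differentiate them. With $\chi=-2\Re\varphi$,
\begin{equation}\label{eq:dDelta}
d\Delta=-(\Delta+\Delta\theta G+G\theta\Delta+G\chi G)\,ds-(\Delta\,d\xi\,\jj G+G\,d\xi\,\jj\Delta).
\end{equation}
The drift of $\varphi$ is $-\sD\varphi+O(\gamma\sqrt m)$ in $\ell^2(\mu)$. Its quadratic variation in that space is $\lesssim\sum W_{ae}|\Delta_{ae}|^2\le\gamma m+\Xi$. Now $\partial_s\mu=-\mu$ and $\partial_s(1+\bar\sD)^{-1}=\bar\sD(1+\bar\sD)^{-1}$. It follows that the drift of $\langle\varphi,(1+\bar\sD)^{-1}\varphi\rangle_\mu$ is $-\|\varphi\|_\mu^2+O(\gamma^{1/4}m+\Xi)$. The main terms cancel in $Q$.

In $d\Xi$, the first term of \eqref{eq:dDelta} gives $-2\Xi$. The It\^o term is $\prec\gamma m$, because $(W^\flat W)_{ae}\prec\gamma$. The terms with $\theta$ are $\prec\gamma\sqrt{\Xi m}$. The term with $\chi$ is $\lesssim\sqrt{\Xi\gamma}\,\|\chi\|_\mu$, as in Step~1 above. This proves the second inequality. Finally apply Gronwall's lemma to $Q+C\Xi$, noting that $\Xi\prec m$.
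\end{proof}

\begin{prop}\label{p:curve}
Let $\nu\ge N^\eps$ and $\Delta=\partial_{\Re w}G$. For each $w$, with overwhelming probability, $m\le2$ at all times. At the final time, $m=1+o(1)$ and $\|\Delta\|\prec\gamma^{1/16}$. The bounds are locally uniform in $w$.
\end{prop}

\begin{proof}
Let $\alpha=\max|\hD_{ae}|$ and $\rho=\max\rho_a$. We stop also when $m=2$, $\alpha^2=\gamma^{3/4}$ or $\rho=\gamma^{1/2}$. By \eqref{eq:master}, both $W\chi^2$ and $(W\rho_\cdot)_a$ are $\lesssim\gamma$.

By \eqref{eq:dDelta}, $\hD_{ae}$ has drift $\lesssim\gamma\sqrt\rho+\|W\chi^2\|_\infty^{1/2}\lesssim\gamma^{1/2}$, and quadratic variation density $\lesssim\gamma(\rho+\alpha^2)$. So $\alpha^2\prec\gamma$.

The It\^o term of $\rho_a$ is at most $\big(\sqrt{(1+2\gamma)\rho_a}+\sqrt{(W\rho_\cdot)_a}\big)^2$. The decay of $\mu$ contributes $-\rho_a$. Including the terms with $\theta$ and $\chi$, the drift of $\rho_a$ is at most $C\gamma^{3/4}$. Its quadratic variation density is bounded by a constant times
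\[
\sum_e\mu_e\Big(|\hD_{ae}|^2|(\hG\hD^*)_{ea}|^2+W_{ae}|(\hD\hD^*)_{ea}|^2\Big)\lesssim\alpha^2\rho+\gamma m\rho+\gamma\rho^2\lesssim\gamma^{5/4}.
\]
So $\rho\prec\gamma^{5/8}$.

A function of $\Delta$ with gradient $C$ has quadratic variation density $\lesssim\rho\hs C^2$. A linear form $\langle\psi,\varphi\rangle_\mu$ has density $\lesssim\rho\|\psi\|_\mu^2$. Hence the martingale parts of $Q$, $\Xi$, $\|\varphi\|_\mu^2$ and $m_4=\hs{\Delta^*\Delta}^2$ are $\prec\gamma^{1/4}$. By (H4) and Lemma~\ref{l:cons}, $\Xi\prec\gamma^{1/4}$ and $Q=1+o(1)$. Since $m\le Q$, the additional stopping does not occur. The drift of $\|\varphi\|_\mu^2$ is $-\|\varphi\|_\mu^2+O_\prec(\tau+\gamma^{1/4})$, so $m=1+o(1)$ at the end.

It remains to bound $m_4=\tr(BB^*)^2$, where $B=R^{1/2}b\bar R^{1/2}$. The noise in \eqref{eq:dR} is $-R^{1/2}(dZ+dZ^*)R^{1/2}$, where
\[
dZ=\sum_ae_ax_a^*\,d\beta_a/\sqrt{\mu_a},\qquad e_a=R^{1/2}\delta_a,\qquad x_a=R^{1/2}Y\delta_a .
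\]
Note that $\sum x_ax_a^*\le1$. Pairing two factors $R$, or two factors $\bar R$, gives
\[
\sum_a\|B^*e_a\|^2\|B^*x_a\|^2/\mu_a\le\rho m .
\]
Pairing $R$ with $\bar R$ gives terms bounded by $\|\varphi\|_\infty\tr|B|^3\lesssim\sqrt\rho\,m^{3/2}$. So $m_4\prec\gamma^{1/4}$.
\end{proof}

On the exceptional event $\hs\Delta\le N^C(1+\|V_t\|)^2$, because $\|G_0^{-1}G_s\|$ and $\|G_sG_0^{-1}\|$ are at most $N^C(1+\|V_t\|)$. So the bounds of Proposition~\ref{p:curve} hold in every $L^p$, and may be integrated in $w$.

\section{Local statistics of the eigenvalues}\label{s:loc}

We run the flow with a final scale $\nu\le N^{c_0/4}$, to be chosen below.

\subsection{Isotropy of the noise}
Let $\xi=\diag(\beta_a/\sqrt{\mu_a})$, and let $X$ be the symmetric Gaussian matrix $n^{-1/2}(g_{ab})$. Let $s_1$ be the time at which $n=n_1=N^{c_0/2}$.

\begin{lem}\label{l:iso}
There are $c_1>0$, independent of $\nu$, and an $\mathcal F_{s_1}$-measurable Gaussian coupling of $\xi$ and $X$ with the following property. For each $w$, with probability at least $1-N^{-c_1}$,
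\[
\mathfrak d:=\E_{\xi,X}\hs{G(w)(\xi-X)\jj G(w)}^2\le n_1N^{-c_1}\qquad\text{at time }s_1 .
\]
\end{lem}

\begin{proof}
Take $w=0$ and $\eps=c_0/2$, so that $\gamma^4=1/n_1$. Consider the times with $n_1\le n\le n_1\gamma^{-1/100}$. Let $\Pi$ be the projection onto constants. Inequality \eqref{eq:SP} bounds $W$ from above on functions of mean zero, and $W=2W'-\sD\ge-\|\sD\|$. So $W'$ and $W''$ both equal $\Pi/2+O(\gamma^{1/4})$ in norm. Also $\hs W^2=\sum\mu_ay_a\prec\gamma^{-1/100}$.

Let $q=\hs{W'}^2$. The martingale part of $\hat R_{ab}$ has $|d\hat R_{ab}|^2=(W'W''+W''W')_{ab}\,ds$ and $(d\hat R_{ab})^2=\frac12(\sF\sF^*)_{ab}\,ds$. The drift of $q$ is therefore
\[
-2q+8\tr(W'^2W'')+O\big(\|\sF\|\hs W^2+q^{3/4}n^{1/4}\|\theta\|_\infty\big)=-2q+1+O_\prec(\gamma^{1/5}).
\]
Hence $\E q\le\frac12+N^{-c}$ at time $s_1$.

Let $\cT$ and $\cT_0$ be the covariance operators of $R^{1/2}\xi\bar R^{1/2}$ and $R^{1/2}X\bar R^{1/2}$, on the space of symmetric matrices. Then $\cT_0=\frac2nR\otimes R$, and
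\[
\hs{\cT-\cT_0}^2=q-\frac4n\sum_a\frac{(R^2)_{aa}^2}{\mu_a}+\frac2{n^2}\big((\tr R^2)^2+\tr R^4\big)\le q-2\Big(\frac{\tr R^2}n\Big)^2+O(1/n).
\]
Since $\tr R^2/n=\frac12+O(\gamma^{1/4})$, we obtain $\E\hs{\cT-\cT_0}^2\le N^{-c}$.

Both operators have trace $n(1+O(\gamma))$. Let $\Lambda=N^{c'}$ with $c'$ small. Apply Proposition~\ref{p:flow} to the same matrix $A+V_t$, with a final scale about $\Lambda n$. It gives $\tr(1+Y\bar Y/\Lambda^2)^{-1}\lesssim\Lambda n$. So $Y$ has $O(\Lambda n)$ singular values below $\Lambda$, and the others contribute $O(n/\Lambda)$ to $\tr R$. Thus $\cT_0$ is the sum of an operator of rank $O(\Lambda^2n^2)$ and a positive operator of trace $O(n/\Lambda)$. Estimating the positive part of $\cT_0-\cT$, we find
\[
\tr|\cT-\cT_0|\lesssim\Lambda n\hs{\cT-\cT_0}+n/\Lambda+\gamma n\le nN^{-c}
\]
with probability at least $1-N^{-c}$. Couple the two Gaussian vectors by applying $\cT^{1/2}$ and $\cT_0^{1/2}$ to the same standard one. The Powers--St\o rmer inequality \cite{PS} gives $\mathfrak d=\hs{\cT^{1/2}-\cT_0^{1/2}}^2\le\tr|\cT-\cT_0|$.

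For another $w$, put $C=G(w)-G(0)$. Then $\E\hs C^2\lesssim1$ by Proposition~\ref{p:curve}. Replacing one factor $G$ by $C$ produces terms such as $C\xi\jj G$ and $CX\jj G$, whose mean square is $\lesssim\hs C^2$. Markov's inequality finishes the proof.
\end{proof}

After time $s_1$, drive $d\xi$ and a matrix noise $dX$ by one Brownian motion, according to this coupling. Both covariances grow like $e^{s-s_1}$, and the law of $V$ is unchanged. Apply Lemma~\ref{l:cons} to each Gaussian component of $\xi-X$. For $\nu\ge N^\eps$, on the event of Lemma~\ref{l:iso}, it gives
\begin{equation}\label{eq:defect}
\E[\mathfrak d(s)1_{s<T}\mid\mathcal F_{s_1}]\prec nN^{-c_1}\qquad(s\ge s_1).
\end{equation}
The point is that the gain $N^{-c_1}$ survives when $n$ is a much smaller power of $N$.

\subsection{Comparison with a full Gaussian matrix}
Choose $\eps_2>0$ small compared with $c_1$, and put
\[
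n_2=N^{\eps_2},\qquad k=\lfloor n_2^{1/10}\rfloor,\qquad\nu=\pi k/2,\qquad\eps=\eps_2/11 .
\]
Let $s_2$ be the time at which $n=n_2$. From then on, let $Y'(w)$ solve $dY'=Y'ds+dX$ with $Y'_{s_2}=Y_{s_2}$. Primes on $G$ and $R$ refer to $Y'$.

\begin{lem}\label{l:comp}
For each $w$, with probability at least $1-N^{-c_1/10}$, we have $\hs{G-G'}\le N^{-c_1/10}$ at all times after $s_2$. At $w=0$, let $b=e^{s-s_2}Y_{s_2}$. Then $\hs{G'b\jj G'}\le n_2^{0.55}$ at the final time, with probability tending to one.
\end{lem}

\begin{proof}
The matrix $G'$ satisfies \eqref{eq:sde} with $dX$ in place of $d\xi$, and with $\theta$ replaced by $\Theta(R')$, where
\[
\Theta(R)=\E_X[X\bar RX^*]-1=(\tr R+R)/n-1 .
\]
Likewise $\theta=\E_\xi[\xi\bar R\xi^*]-1$. Writing $\bar R=\bar R^{1/2}\bar R^{1/2}$ and using Cauchy--Schwarz, we get $\hs{G(\theta-\Theta(R))G}\lesssim\sqrt{n\mathfrak d}$.

Stop at $T$, or when $C=G-G'$ has $\hs C=1$. Until then $\hs G+\hs{G'}\lesssim\sqrt n$, and $R-R'$ has trace norm $\lesssim\sqrt n\hs C$. Hence
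\[
\hs{G\Theta(R)G-G'\Theta(R')G'}\lesssim\hs C,\qquad\E_X\hs{GX\jj G-G'X\jj G'}^2\lesssim\hs C^2 .
\]
So the drift of $\hs C^2$ is at most a constant times $\hs C^2+n\mathfrak d$. By \eqref{eq:defect} and Gronwall's lemma, the stopped expectation is at most $n_2^{O(1)}N^{-c_1/2}$. The maximal inequality gives the first claim.

For the second, repeat the proof of Lemma~\ref{l:cons} for $Y'$, as long as the first claim holds. Then $\|\Theta(R')\|\lesssim\gamma$. Also $|\Re\tr G'^2|/n\lesssim\gamma^{1/4}$, since $\Re\tr G^2=\langle1,\sD1\rangle_\mu$. Let $\psi=\tr F/n$, so that $n|\psi|^2\lesssim m$. The drift of $m$ is now
\[
2(|\tr F|^2+\hs F^2)/n+O(\gamma)m=2n|\psi|^2+O(\gamma)m .
\]
Differentiate the equation for $\tr R'/n$ in the direction $b$. We find that $\psi$ has drift $-\psi\Re\tr G'^2/n+O(\gamma\sqrt{m/n})$, and quadratic variation density $O(m/n^3)$. Hence $m+2n|\psi|^2$ has drift $O(\gamma^{1/4})m$. Initially $m\le\tr R\le2n_2$, so its stopped expectation remains $O(n_2)$.
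\end{proof}

\subsection{The low block}
From now on all matrices are taken at the final time, where $Y=n_0(A+V)/\nu$. Let $\sigma_j$ be the singular values of $Y'(0)$, in increasing order. Apply Proposition~\ref{p:flow} with the final scales $C\nu$, for fixed $C>0$. With Lemma~\ref{l:comp} it gives
\[
\frac1k\sum_j\frac{C^2}{C^2+\sigma_j^2}\longrightarrow\frac{\pi C}2\qquad\text{in probability}.
\]
By the continuity theorem for Stieltjes transforms, $k^{-1}\sum\delta_{\sigma_j}$ converges vaguely to Lebesgue measure on $\R_+$. The same identity bounds the tail sums. So \eqref{eq:outer} holds in probability.

Let $\cL$ be the span of the first $k$ Takagi vectors of $Y'(0)$. Choose orthonormal bases of $\cL$ and $\cL^\perp$ as measurable functions of $\cL$. In them, $Y'(0)=Y'_{\rm low}\oplus Y'_{\rm high}$. Let $\mathcal H$ be generated by $\mathcal F_{s_2}$, $\cL$ and $Y'_{\rm high}$.

\begin{lem}\label{l:low}
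With probability tending to one, the law of $Y'_{\rm low}$ given $\mathcal H$ is within $o(1)$ in total variation of the law of $U\Sigma U^T$. Here $U$ is Haar on $U(k)$, and $\Sigma$ is independent with the law in Lemma~\ref{l:edge}.
\end{lem}

\begin{proof}
Given $\mathcal F_{s_2}$, the matrix $Y'(0)$ has density proportional to $\exp(-\hs{Y'-b}^2/2v)$, where $v=(n_2-\nu)/\nu^2$. By Takagi's Jacobian, Lebesgue measure alone would give exactly the stated conditional law. The Gaussian factor depends on $Y'_{\rm low}$ through $\exp(-\hs{Y'_{\rm low}-b_{\rm low}}^2/2v)$, and $b_{\rm low}$ is $\mathcal H$-measurable. With probability tending to one, $\sigma_{k+1}\le2$. Then $\hs{Y'_{\rm low}}\le2\sqrt k$, and $\hs{b_{\rm low}}\lesssim n_2^{0.55}$ by Lemma~\ref{l:comp}. The exponent therefore varies by $O(k^{5/2}n_2^{-0.45})=o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Fix $r\ge1$. The statements below hold with probability tending to one.

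\emph{Step 1: a chart.} By Proposition~\ref{p:curve} and Morrey's inequality, there is $c_2>0$ such that $\|G(w)-G(0)\|\le N^{-c_2}$ for $|w|\le5r$. Split the relation $y=Y(w)x$ into low and high components, in the bases just chosen, and solve it for $(y_l,x_h)$ in terms of $(x_l,y_h)$. Call the resulting matrix $Z(w)$, and define $Z'(w)$ from $Y'(w)$ in the same way. The block $Z_{ll}$ is the Schur complement of $Y_{hh}$.

The matrix $Z'(0)=Y'_{\rm low}\oplus(Y'_{\rm high})^{-1}$ is bounded. The matrix $Z$ represents the graph of $Y$ after a unitary change of coordinates. So near $Z'(0)$ the correspondence between $Z$ and $G$ is bi-Lipschitz, in both the operator and Hilbert--Schmidt norms. Hence $Z(w)$ is holomorphic on $|w|\le5r$, with $\|Z(w)-Z'(0)\|\lesssim N^{-c_2}$ after decreasing $c_2$. The zeros of $\det Y(w)$ there are those of $\det Z_{ll}(w)$. Adding $\mathsf E$ changes $Z$ by $O(N^{-1})$ in Hilbert--Schmidt norm.

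\emph{Step 2: linearity.} In this chart,
\begin{equation}\label{eq:metric}
m(w)=\hs{(1+ZZ^*)^{-1/2}\,\partial_wZ\,(1+Z^*Z)^{-1/2}}^2 .
\end{equation}
Freezing the outer factors at $w=0$ changes this by a factor $1+o(1)$, and leaves the squared norm of a holomorphic function. By Proposition~\ref{p:curve}, both its value at $0$ and its mean over the disc tend to $1$. By Parseval's formula the function is asymptotically constant. So, on $|w|\le4r$,
\[
\hs{Z(w)-Z(0)-w\,\partial_wZ(0)}\to0,\qquad\hs{\partial_wZ(0)}\lesssim1,\qquad\|\partial_wZ(0)\|\lesssim N^{-c_2}.
\]

\emph{Step 3: independence.} The difference $Y'(w)-Y'(0)$ is $\mathcal F_{s_2}$-measurable. Hence $Z'(w)-Z'(0)$ does not involve $Y'_{\rm low}$, and is $\mathcal H$-measurable. Apply Lemma~\ref{l:comp} at $p=\lceil\log^2N\rceil$ equally spaced points of the circle $|w|=2r$. Let $\tilde Z(w)$ be the polynomial of degree less than $p$ which interpolates $Z'(w)-Z'(0)$ at these points. It is $\mathcal H$-measurable. By Step~2, on $|w|\le2r$,
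\[
\hs{Z(w)-Z'(0)-\tilde Z(w)}\lesssim pN^{-c_1/10}+2^{-p}\le k^{-10}.
\]
Put $K(w)=\tilde Z_{ll}(w)$ and $K_1=\partial_wK(0)$. The zeros we are studying are thus those of
\[
\det\big(Y'_{\rm low}+K(w)+K_2(w)\big),\qquad\hs{K_2}\le k^{-2},
\]
where $K$ is $\mathcal H$-measurable, $\hs{K(w)-wK_1}\to0$, $\hs{K_1}\lesssim1$ and $\|K_1\|\to0$.

\emph{Step 4: the scale.} Let $\nu'=N^{\eps'}$ with $0<\eps'<\min(c_2,\eps)/2$, and put $\eta=\nu'/\nu$. Proposition~\ref{p:curve} with the final scale $\nu'$ shows that $m(0)\to1$ for the matrix $Y/\eta$ as well. In the chart, this rescaling divides $Z_{ll}$ by $\eta$, multiplies $Z_{hh}$ by $\eta$, and leaves the mixed blocks unchanged.

Put $r_i=\eta^2/(\eta^2+\sigma_i^2)$. By Proposition~\ref{p:flow} and Lemma~\ref{l:comp}, the sum of all $r_i$ is $\nu'(1+o(1))$. The indices $i>k$ contribute $O(\eta^2k)=o(\nu')$. In \eqref{eq:metric}, the mixed blocks contribute $O(\nu'N^{-2c_2})$, and the high block $O(\eta^2)$. Writing $Y'_{\rm low}=U\Sigma U^T$, we are left with
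\[
\eta^{-2}\sum_{i,j\le k}r_ir_j\,|(K_1^U)_{ij}|^2\longrightarrow1 .
\]
By Lemma~\ref{l:low} we may take $U$ Haar, independent of $\Sigma$ and $\mathcal H$. The variables $k^2|(K_1^U)_{ij}|^2$ have bounded moments. For distinct indices they are asymptotically independent, with mean $\hs{K_1}^2+o(1)$, as in the proof of Proposition~\ref{p:det}. Each weight $r_i/\nu'$ tends to $0$. By Chebyshev's inequality, the left side above is
\[
(\nu'/\eta k)^2\hs{K_1}^2+o(1)=\frac{\pi^2}4\hs{K_1}^2+o(1).
\]
So $\hs{K_1}\to2/\pi$ in probability.

Pass to a subsequence along which these $\mathcal H$-measurable limits hold almost surely. Conditionally on $\mathcal H$, Lemmas~\ref{l:edge} and \ref{l:low} provide the remaining hypotheses of Proposition~\ref{p:det}, whose proof applies on a fixed disc. The zeros in $|w|<r$ therefore converge to $\cZ$. As $r$ is arbitrary, this proves Theorem~\ref{t:main}. \qed

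\end{document}
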